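\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\mi}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Observation}[Theorem]{Observation}
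\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title[Hyperbolicity and complete affine manifolds]{Hyperbolicity and compactness of complete affine manifolds with parallel volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Many hyperbolic groups act properly discontinuously on $\RR^n$ by volume-preserving affine transformations, beginning with the free groups of Margulis. We prove that the quotient is never compact. This holds for all acylindrically hyperbolic groups, in every dimension, with no further assumption on the linear part. Two consequences follow for a closed negatively curved manifold. (1) It carries no complete flat pseudo-Riemannian metric, of any signature. (2) If its first Betti number is zero, it carries no complete affine structure.
\end{abstract}

\maketitle

\section{Introduction}

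A \emph{complete affine manifold} is the quotient of $\RR^n$ by a group $\Gamma$ of affine transformations acting freely and properly discontinuously. It has \emph{parallel volume} if $\Gamma$ preserves Lebesgue measure. This is the case for complete flat pseudo-Riemannian manifolds, and whenever the first Betti number vanishes. The Auslander conjecture \cite{aus64} predicts that $\Gamma$ is virtually solvable if the quotient is compact.

Without compactness, negatively curved groups do occur. Margulis \cite{mar83} found proper actions of nonabelian free groups on $\RR^{2,1}$. Danciger--Gu\'eritaud--Kassel \cite{dgk16} proved that the quotients with convex cocompact linear part are open handlebodies, and later \cite{dgk20} made all right-angled Coxeter groups act properly. A well-known weak form of the Auslander conjecture says that such constructions cannot give a closed manifold: the fundamental group of a closed complete affine manifold should never be nonelementary word hyperbolic (see \cite{cho22,cho25}).

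\subsection{Hyperbolic groups and compact quotients}

We prove this weak form for manifolds with parallel volume, and for a much larger class of groups. A group is \emph{acylindrically hyperbolic} if it has a nonelementary acylindrical action on a Gromov hyperbolic space \cite{osi16}.

\begin{Theorem}\label{thm:main}
Let $\Gamma$ be a group of volume-preserving affine transformations acting properly discontinuously and cocompactly on $\RR^n$. Then $\Gamma$ is not acylindrically hyperbolic.
\end{Theorem}

The class contains the nonelementary hyperbolic and relatively hyperbolic groups, and the fundamental groups of closed nonpositively curved manifolds of rank one and dimension at least two \cite{osi16,sis18}. Since $\log|\det|$ is a homomorphism to $\RR$, we obtain:

\begin{Corollary}
Let $N$ be a closed manifold with acylindrically hyperbolic fundamental group, for instance a negatively curved manifold.
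\begin{enumerate}
\item $N$ has no complete affine structure with parallel volume. In particular it has no complete flat pseudo-Riemannian metric, of any signature.
\item If $b_1(N)=0$, then $N$ has no complete affine structure.
\end{enumerate}
\end{Corollary}

Earlier results restrict either the dimension or the linear part. The Auslander conjecture is known for $n\leq 6$ \cite{fg83,tom16,ams20}, in signatures $(n-1,1)$ and $(n-2,2)$ \cite{gk84,ams05}, and when the Zariski closure has no simple subgroup of higher rank (see \cite{tom16}). The closest result is due to Choi \cite{cho22,cho25}, who excluded word hyperbolic groups whose linear part is Anosov, without assuming parallel volume.

We do not prove the full Auslander conjecture, and we have not been able to remove the assumption on the volume. One half of the Markus conjecture predicts that this assumption is automatic.

\subsection{Counting with a Margulis invariant}

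We attach two numbers to suitable elements $\gamma\in\Gamma$. The \emph{weight} $w(\gamma)$ is the factor by which $\gamma$ contracts volume in its $d\geq1$ stable directions. The number $\phi(\gamma)$ generalizes the Margulis invariant. The translate by $\gamma$ of a fixed ball meets the ball of radius $R$ in volume at most about $R^{n-d}\,w(\gamma)/\phi(\gamma)$. On the other hand, properness and hyperbolicity force the elements with $\phi\leq k$ to have total weight at most about $k$. Each dyadic range of $\phi$ therefore covers a volume of about $R^{n-d}$, which is too little.

Two difficulties stand in the way. As the linear part need not be Anosov, the relevant elements might barely contract some stable direction. We exclude this by an extremal argument. As the linear part need not be reductive, their size might grow faster than every power of $R$, and the error terms would then absorb the factor $R^{d}$. In that case we gain a power of the size by a random walk argument.

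Several ingredients adapt known ideas. The invariant $\phi$ comes from a version of the opposite sign lemma of Margulis (see \cite[\S6.1]{dgk16}), close in spirit to the work of Abels--Vinberg \cite{av20} on nilpotent semigroups. Products in general position go back to Abels--Margulis--Soifer \cite{ams95} and Benoist \cite{ben97}, and were used for counting by Quint \cite{qui02}. Lemma~\ref{lem:kraft} is modeled on the Kraft--McMillan inequality for codes, and Lemma~\ref{lem:nash} uses the method of Nash \cite{nas58}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} sets up products without cancellation. Section~\ref{sec:count} counts them using properness. Section~\ref{sec:margulis} constructs $\phi$. Section~\ref{sec:tiles} extracts from cocompactness a large set of elements, and Section~\ref{sec:markers} shows that they contract strongly. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

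\section{Notation and preliminaries}\label{sec:prelim}

Throughout the paper $\Gamma$ is a supposed counterexample to Theorem~\ref{thm:main}, acting on $V=\RR^n$. Affine maps are viewed as matrices on $\hat V=V\oplus\RR$. We write $\mi{x}\geq1$ for the largest absolute value of a minor of $x$, including the empty minor, and $B_r$ for the ball of radius $r$ about the origin. We fix a large ball $B\supset B_{10}$ with $\Gamma B=V$. By properness, each point lies in a bounded number of translates $\gamma B$. The letters $C,c$ denote positive constants, and $\asymp$ means comparable up to such constants.

\subsection{The Zariski closure}

After passing to a finite-index subgroup, $\Gamma$ is torsion-free and its Zariski closure $G$ is Zariski connected. Write $G=H\ltimes U$, where $U$ is the unipotent radical and the reductive group $H$ fixes the origin. By Goldman--Hirsch \cite{gh86}, the Zariski closure of the holonomy of a closed complete affine manifold is transitive. Hence $U$ is transitive on $V$.

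Take a $G$-invariant filtration of $\hat V$ on whose quotients $U$ acts trivially, and split it by an $H$-invariant grading. For a matrix $x$ preserving the filtration, let $\pi(x)$ be its diagonal part for this grading. The map $\pi$ is multiplicative and restricts to the projection $G\to H$. We use a scalar product for which the grading is orthogonal, $H$ is stable under transposition, and a maximal split torus $A\subset H$ is symmetric.

\subsection{Reduced elements}

Let $\Gamma$ act acylindrically and nonelementarily on a geodesic hyperbolic space $X$ with basepoint $o$, and put $|\gamma|=d(o,\gamma o)$. Fix a loxodromic $f\in\Gamma$ with fixed points $f^\pm$. After rescaling, $X\cup\partial X$ carries a visual distance comparable to $e^{-(x|y)}$.

Call $\gamma$ \emph{$t$-reduced} if $|\gamma|\geq D$ and $\gamma^{\pm1}o$ is within visual distance $t\eta$ of $f^\pm$. Call it \emph{reduced} if it is $20$-reduced. For small $\eta$ the Gromov product $(\alpha^{-1}o|\beta o)$ of reduced elements is bounded, so $|\alpha\beta|=|\alpha|+|\beta|+O(1)$. For large $D$, any product of $t$-reduced elements is $(t+\frac14)$-reduced when $t\leq19$. Let $\cR$ be the semigroup generated by the $\frac12$-reduced elements. Two reduced elements $\alpha,\alpha'$ are \emph{aligned} if $\alpha\beta=\alpha'\beta'$ for some $\beta,\beta'$, each reduced or trivial.

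\begin{Lemma}\label{lem:hyp}
For suitable $\eta$ and $D$:
\begin{enumerate}
\item $\Gamma=F\cR F$ for a finite set $F$. In particular $\cR$ is Zariski dense in $G$.
\item Given $\alpha'$, at most $C$ elements $\alpha$ aligned with $\alpha'$ have $|\alpha|\leq|\alpha'|$ and $|\alpha|$ in a given unit interval.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Fix $h_1,h_2\in\Gamma$ with $h_1f^+\neq h_2f^+$. For any $\gamma$, one of the products $(\gamma^{-1}o|h_if^+)$ is uniformly bounded. For a fixed large $s$, the element $\gamma'=\gamma h_if^s$ is then long and $\gamma'^{-1}o$ is close to $f^-$. Do the same on the left.

(2) Fix $s$ and take $\eta$ small in terms of $s$. The points $\alpha o$ and $\alpha f^{-s}o$ lie within a distance $r$, independent of $s$, of prescribed points of a geodesic $[o,\alpha'o]$. For two such elements, $\alpha_1^{-1}\alpha_2$ moves both $o$ and $f^{-s}o$ by at most $2r$. For large $s$, acylindricity bounds their number.
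\end{proof}

This lemma is our only use of acylindricity.

\subsection{Generic elements}

Let $a(\gamma)$ and $\lambda(\gamma)$ be the Cartan and Jordan projections of $\pi(\gamma)$. The word \emph{character} will refer to the weights $\chi$ of $A$ on $\hat V$. Call $g\in\cR$ \emph{generic} if distinct characters take distinct values on $\lambda(g)$. Say that $\gamma$ has \emph{type $g$} if $\chi(a(\gamma))\geq\chi'(a(\gamma))-C$ whenever $\chi(\lambda(g))>\chi'(\lambda(g))$.

\begin{Lemma}\label{lem:type}
For some $C$, every $\gamma\in\cR$ has the type of one of finitely many generic elements.
\end{Lemma}

\begin{proof}
By \cite{ams95} and \cite[\S4]{ben97}, multiplying $\gamma$ by one of finitely many elements of $\cR$ gives an element $\gamma'$ such that $\lambda(\gamma')$ is regular and equal to $a(\gamma)+O(1)$. For $x$ in the open Bruhat cell attached to $\gamma'$ we have $\lambda(\gamma'^sx)=s\lambda(\gamma')+a_x+o(1)$, where $a_x$ is the logarithm of the $A$-component of $\pi(x)$. By Zariski density, some $x\in\cR$ has $a_x$ separating the characters. For large $s$ the element $\gamma'^sx$ is generic and $\gamma$ has its type. There are finitely many orderings of the characters.
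\end{proof}

\subsection{Splittings and tight elements}

Fix a generic $g$, and choose $H$ and $A$ so that the hyperbolic part of $g$ lies in $A$. Order the characters by their values on $g$. A \emph{splitting} is a decomposition $V=V_+\oplus V_0\oplus V_-$ into sums of eigenspaces of $A$, where $V_+$ corresponds to the highest few positive characters and $V_-$ to the lowest few negative ones. These two spaces may be zero. The \emph{fine} splitting is the one with $V_0=V^A$.

The \emph{pivots} of an affine map $\gamma$ are its principal minors on $V_+$ and on $V_+\oplus\hat V_0$. If they are nonzero, then
$$\gamma=l(\gamma)\,d(\gamma)\,u(\gamma),\qquad d(\gamma)=\operatorname{diag}(\gamma_+,z(\gamma),\gamma_-),$$
where $l$ and $u$ are block lower and upper unipotent and $z(\gamma)$ is an affine map of $V_0$. The entries of $l$, $u$, $\gamma_+^{-1}$, $z^{\pm1}$ and $\gamma_-$ are quotients of minors of $\gamma$ by pivots. We set
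\begin{gather*}
\theta(\gamma)=\max\big(\|\gamma_+^{-1}\|\,\|z\|,\ \|\gamma_-\|\,\|z^{-1}\|\big),\qquad
\zeta(\gamma)=\max\big(\|z\|,\|z^{-1}\|\big),\\
w(\gamma)=|\det\gamma_-|,\qquad w(\cA)=\sum_{\gamma\in\cA}w(\gamma).
\end{gather*}
Let $\mathfrak U$ and $\mathfrak L$ be the sets of upper and lower factors of elements of $G$. Their Zariski closures are irreducible.

\begin{Lemma}\label{lem:general}
There are $\eps_1>0$ and a finite set $F'\subset\cR$ such that each set $F'\gamma F'$ contains an element $\gamma'$ in \emph{general position}, in the following sense. For every splitting, and all $u\in\mathfrak U$ and $l\in\mathfrak L$ within $\eps_1$ of $1$, each pivot of $u\gamma'l$ is comparable to $\exp\sum\chi(a(\gamma'))$, the sum being taken with multiplicity over the corresponding characters.
\end{Lemma}

\begin{proof}
The pivots of $\gamma$ are those of $\pi(\gamma)$. Each is the highest weight coefficient $\langle v,\pi(\gamma)v\rangle$ of an irreducible representation of $H$, in which $\pi(\gamma)$ has norm $\exp\sum\chi(a(\gamma))$. By Zariski density and compactness, finitely many left and right multipliers suffice to make all these coefficients comparable to the norms. The factors $l$ and $u$ replace $v$ by nearby vectors of the same representation.
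\end{proof}

If $u(\alpha)l(\beta)=l''ju''$ is a block factorization, then
\begin{equation}\label{eq:prod}
\begin{gathered}
l(\alpha\beta)=l(\alpha)\,d(\alpha)l''d(\alpha)^{-1},\qquad u(\alpha\beta)=d(\beta)^{-1}u''d(\beta)\,u(\beta),\\
d(\alpha\beta)=d(\alpha)\,j\,d(\beta),\qquad \alpha=l(\alpha\beta)\,d(\alpha)\,l''^{-1}u(\alpha).
\end{gathered}
\end{equation}
The two conjugations contract by factors $C\theta(\alpha)$ and $C\theta(\beta)$.

Fix $\eps_0\ll\eps_1$ and then $c_0\ll\eps_0$. The \emph{left data} of $\gamma$ are $(l(\gamma),\gamma o)$ and its \emph{right data} are $(u(\gamma),\gamma^{-1}o)$. We measure the first coordinate by $\eps_0^{-1}\max_\pm\|l^{\pm1}-l'^{\pm1}\|$, the second by the visual distance divided by $\eta$, and take the maximum.

\begin{Definition}
An element $\gamma\in\Gamma$ is \emph{$t$-tight} if $\theta(\gamma)\leq c_0$, $|\gamma|\geq D$, and its left and right data are within $t$ of $(1,f^+)$ and $(1,f^-)$. It is \emph{tight} if it is a product of $10$-tight elements.
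\end{Definition}

The next facts follow from \eqref{eq:prod} by summing geometric series.

\begin{Observation}\label{obs:tight}
\begin{enumerate}
\item For $t\leq10$, a product of $t$-tight elements is $(t+1)$-tight.
\item For tight $\alpha,\beta$, the matrices $l'',j,u''$ are close to $1$. Thus $w(\alpha\beta)\asymp w(\alpha)w(\beta)$ and $\theta(\alpha\beta)\leq C\theta(\alpha)\theta(\beta)$. The left data of $\alpha\beta$ are within $C(\theta(\alpha)+e^{-|\alpha|})$ of those of $\alpha$, and similarly on the right.
\item If $\gamma$ is reduced with nonzero pivots, then $g^s\gamma g^s$ is $1$-tight for large $s$, uniformly over tight $\gamma$. Hence the elements which are $1$-tight for every splitting generate a Zariski dense semigroup.
\end{enumerate}
\end{Observation}

Inversion exchanges left and right, and $V_+$ and $V_-$. It replaces $w(\gamma)$ by $|\det\gamma_+|^{-1}$, which equals $w(\gamma)|\det z(\gamma)|$ because $\Gamma$ preserves volume. This symmetry is the essential use of the volume assumption.

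\section{Counting tight elements}\label{sec:count}

In this section the splitting is arbitrary and $r\geq2$.

\begin{Lemma}\label{lem:count}
\begin{enumerate}
\item An element $W$ has at most $r^C$ factorizations $W=\alpha\beta$ into tight elements with $\zeta(\alpha)\leq r$.
\item The tight elements with $\zeta\leq r$ have total weight at most $r^C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:prod}, $l(W)^{-1}\alpha B$ contains $z(\alpha)(B_1\cap V_0)$, a subset of $B_{Cr}\cap V_0$ of volume at least $r^{-C}$ in $V_0$. Likewise $\gamma B\supset l(\gamma)d(\gamma)B_1$ meets $B_{Cr}$ in volume at least $r^{-C}w(\gamma)$. Both statements follow from the bounded overlap of the translates of $B$.
\end{proof}

The next proposition is the point where the two geometries meet. It says that, for almost all words, a later cut in $X$ is also a deeper cut for the affine action. For $0<\lambda<1$, call \emph{gate} a tight element $\mu$ with $\theta(\mu)\leq\lambda$, $\zeta(\mu)\leq r$ and $|\mu|\leq r$.

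\begin{Proposition}\label{prop:nested}
There is a set of \emph{bad} elements, of weight at most $r^C\sqrt\lambda$, with the following property when $r^C\sqrt\lambda$ is small. Suppose that $W=\alpha\mu\beta=\alpha'\mu'\beta'$ is not bad, where $\mu,\mu'$ are gates, the other factors are tight with $\zeta\leq r$, and $|\alpha\mu|+C\leq|\alpha'|$. Then $\delta=(\alpha\mu)^{-1}\alpha'\mu'$ satisfies $\theta(\delta)\leq r^C\sqrt\lambda$. Its left data are within $C(\theta(\delta)+e^{-|\delta|})$ of those of $\beta$, and its right data are as close to those of $\alpha'\mu'$.
\end{Proposition}

\begin{proof}
We first bound the weight of the elements $W$ having such factorizations with
\begin{equation}\label{eq:bad}
\|(\alpha\mu)_-^{-1}\alpha'_-\|>\lambda^{-1/2}.
\end{equation}
Work in $V_0\oplus V_-$, whose volume is preserved by lower factors. Put $Q(\gamma)=l(\gamma)(B_{r_1}\times\gamma_-B_{r_2})$, where $r_1\ll r_2$ are large fixed powers of $r$. If $\gamma$ is one of $\alpha,\alpha\mu,\alpha'$, then \eqref{eq:prod} gives
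\begin{equation}\label{eq:box}
l(W)(B_{r_1}\times\gamma_-B_{r_2/2})\subset Q(\gamma)\subset l(W)(B_{r_1}\times\gamma_-B_{2r_2}).
\end{equation}
Fix $\alpha,\mu,\alpha'$ arising in this way, and let $E,E_1,E'$ be the images of the unit ball of $V_-$ under $\alpha_-$, $(\alpha\mu)_-$, $\alpha'_-$. For each corresponding $W$, the set $l(W)(z(W)B_1\times W_-B_1)$ lies in $WB\cap Q(\alpha\mu)\cap Q(\alpha')$ and has volume at least $r^{-C}w(W)$. By bounded overlap and \eqref{eq:box}, these $W$ have total weight at most $r^C\vol(E_1\cap E')$.

In the norm with unit ball $E'$, the ellipsoid $E_1$ has a semiaxis shorter than $\sqrt\lambda$, by \eqref{eq:bad}. Since $E\supset(2\lambda)^{-1}E_1$, we get
$$\vol(E_1\cap E')\leq C\sqrt\lambda\,\vol(E\cap E')\leq r^C\sqrt\lambda\,\vol\big(\alpha B\cap Q(\alpha')\big).$$
The last step holds because $\alpha B\cap Q(\alpha')$ contains $l(W)(z(\alpha)B_1\times(E\cap E'))$. By Lemma~\ref{lem:hyp}.(2), the pair $(\alpha,\alpha')$ leaves at most $Cr$ choices for $\mu$. Summing over $\mu$ and $\alpha$ gives at most $r^C\sqrt\lambda\,\vol Q(\alpha')\leq r^C\sqrt\lambda\,w(\alpha')$. Summing over $\alpha'$ gives $r^C\sqrt\lambda$, by Lemma~\ref{lem:count}.(2).

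We declare these $W$ bad, together with those obtained by applying the same argument to $W^{-1}$. For the others, \eqref{eq:bad} fails and $\|(\mu'\beta')_+\beta_+^{-1}\|\leq\lambda^{-1/2}$. Taking the gate $\mu'$ into account, the block diagonal matrix $d=d(\alpha\mu)^{-1}d(\alpha'\mu')$ has $\|d_-\|,\|d_+^{-1}\|\leq C\sqrt\lambda$. The last formula of \eqref{eq:prod} gives $\delta=c_1dc_2$ with $c_1,c_2$ close to $1$. So $\delta$ has a block factorization with $l,u$ close to $1$ and $\theta(\delta)\leq r^C\sqrt\lambda$. The statement on its data follows from \eqref{eq:prod} applied to $\beta=\delta\beta'$ and $\alpha'\mu'=(\alpha\mu)\delta$, and from the fact that $\alpha\mu o$ and $\alpha'\mu'o$ lie near $[o,Wo]$ in this order.
\end{proof}

\section{A Margulis invariant}\label{sec:margulis}

From now on the splitting is the fine one unless stated otherwise. We have $V_-\neq0$. Otherwise $V_+=0$ by volume preservation, so $A$ is trivial and $G$ is amenable, whereas its discrete subgroup $\Gamma$ contains a free group.

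The centralizer of $A$ in $G$ acts on $V_0$ through a group $Z=K\ltimes N$, where $K$ is compact and orthogonal and $N$ is unipotent. As $U$ is transitive on $V$, the group $N$ is transitive on $V_0$. On the open Bruhat cell of $G$, the map $z$ is the action of the component in this centralizer. Thus $z$ is a rational map from $G$ onto $Z$. Note that a product of $j$ elements of $Z$ of norm at most $r$ has norm at most $(2jr)^C$.

\subsection{The opposite sign lemma}

For a homomorphism $\phi:Z\to\RR$ we write $\phi(\gamma)=\phi(z(\gamma))$. By \eqref{eq:prod}, $\phi(\alpha\beta)=\phi(\alpha)+\phi(\beta)+O(1)$ for tight $\alpha,\beta$.

\begin{Proposition}\label{prop:sign}
There is a continuous homomorphism $\phi:Z\to\RR$ which, on tight elements, is bounded below and unbounded above.
\end{Proposition}

\begin{proof}
Let $b(\gamma)$ be the image of the $N$-component of $z(\gamma)$ in $\mathfrak b=N/[N,N]$. The group $Z$ acts transitively and isometrically on $\mathfrak b$. By \eqref{eq:prod},
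\begin{equation}\label{eq:insert}
z(\alpha g^s\beta)=z(\alpha)\,z(g)^s\,\big(1+O(e^{-cs})\big)\,z(\beta)
\end{equation}
uniformly over tight $\alpha,\beta$. We take $s$ along a sequence for which the $K$-component of $z(g)^s$ tends to $1$. The $K$-components of tight elements generate a Zariski dense, hence dense, subsemigroup of $K$. So, by appending to a tight word one of finitely many \emph{correctors} $g^s\gamma g^s$, we can prescribe its $K$-component to any fixed accuracy.

Let $\Omega$ be the set of limits of $b(\gamma)/|b(\gamma)|$, for tight $\gamma$ with $|b(\gamma)|\to\infty$. Prepending correctors shows that $\Omega$ is $K$-invariant. We claim that it spans $\mathfrak b$. Let $\mathfrak b_1$ be a nonzero $K$-equivariant quotient of $\mathfrak b$. If $b$ were bounded in $\mathfrak b_1$, then $z(g)$ would fix a point of $\mathfrak b_1$ and $z(g)^s$ would tend to the identity there. By \eqref{eq:insert}, the isometries $z(\gamma)$ would generate a bounded semigroup and have a common fixed point, contrary to Zariski density. So some $b(\gamma)$ is very large in $\mathfrak b_1$. Repeating $\gamma$, with correctors in between, gives words whose $b$ grows linearly in $\mathfrak b_1$ and at most linearly in $\mathfrak b$. This proves the claim.

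Suppose that $\Omega$ lies in a closed half-space. The linear forms which are nonnegative on $\Omega$ form a nonzero $K$-invariant cone containing no line. Averaging gives a nonzero $K$-invariant one, hence a homomorphism $\phi$. It is unbounded above on tight elements. If some $\phi(\gamma)$ were very negative, the powers of $\gamma$ would give a point of $\Omega$ where $\phi<0$.

Otherwise a finite subset of $\Omega$ spans $\mathfrak b$ positively. The asymptotic cone of a word metric on $N$ is a Carnot group with horizontal space $\mathfrak b$ \cite{pan83}. By Chow's theorem, each point of its unit sphere is joined to a point arbitrarily near the identity by a horizontal polygon of bounded length with sides in these finitely many directions. We can follow such a polygon by appending words from a finite set, with large $b$ nearly in those directions, separated by correctors. The relative error in velocity is as small as we like, and the components of these words in $[N,N]$ vanish in the cone. Hence any tight $\alpha$ with large $N$-component has a tight extension $\alpha\beta$ whose $N$-component is at most half as long. Iterating gives infinitely many tight $\gamma$ with $z(\gamma)$ bounded. The sets $\gamma B$ then all meet one compact set, contradicting properness.
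\end{proof}

We fix $\phi$. It is a polynomial in the entries of $z$.

\begin{Lemma}\label{lem:minors}
We have $|\phi(z)|\leq C\mi{z}$ for all $z\in Z$.
\end{Lemma}

\begin{proof}
We may assume $z\in N$. Then $\phi(z)$ is linear in $\log z=\frac1{2\pi i}\oint(t-z)^{-1}\log t\,\mathrm dt$, where the integral is over $|t-1|=\frac12$. Here $\det(t-z)$ is a power of $t-1$, and the entries of the adjugate of $t-z$ are bounded linear combinations of minors of $z$.
\end{proof}

\subsection{Letters}

Fix a $Z$-equivariant affine quotient $P$ of $V_0$, of positive dimension, on which $N$ acts by translations and $K$ irreducibly. Let $y(z)\in P$ be the image of $z(0)$, and write $y(\gamma)=y(z(\gamma))$.

Let $v_0$ be the Pl\"ucker point of the subspace $V_+\oplus\hat V_0$, and $\mathbb P$ the projective span of $Gv_0$. Let $\cO\subset\mathbb P$ be the closure of the set of points $lv_0$, for $l\in\mathfrak L$ with $\|l^{\pm1}-1\|\leq11\eps_0$. Then $\gamma v_0\in\cO$ for tight $\gamma$, and $\gamma\cO\subset\cO$ for $10$-tight $\gamma$.

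\begin{Lemma}\label{lem:letters}
Given $C'$, there is a finite set $\cS$ of elements, $1$-tight for every splitting and with $\phi\geq C'$, such that:
\begin{enumerate}
\item the sets $\sigma\cO$, for $\sigma\in\cS$, are disjoint;
\item if $\alpha,\beta$ are tight and $z(\alpha\sigma\beta)=z(\alpha)k_\sigma z(\beta)$, then each point of $P$ is moved by at least $c$ by one of the isometries $k_\sigma k_{\sigma'}^{-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $\sigma=g^s\tau g^s$, with $s$ large and $\tau$ in a finite set of tight elements with large $\phi$. By Zariski density we may choose the $\tau$ with nonzero pivots and distinct points $\tau v_0$, which gives (1). If $K$ acts trivially on $P$, we also ask that two of the $z(\tau)$ be different translations of $P$. Otherwise we ask that the rotation parts of the $z(\tau)z(\tau')^{-1}$ have no common nonzero fixed vector. In both cases each point is moved by a definite amount, and this is stable under perturbation and conjugation in $Z$. Now (2) follows from \eqref{eq:insert}.
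\end{proof}

We fix $\cS$, with $C'$ much larger than the lower bound and the additivity defect of $\phi$.

\section{Tiles}\label{sec:tiles}

We now use cocompactness. Put $v(\gamma)=\vol(\gamma B\cap B_R)$. Call $(u,l)\in\mathfrak U\times\mathfrak L$ \emph{small} if $u^{\pm1},l^{\pm1}$ are within $11\eps_0$ of $1$.

\subsection{A large family}

\begin{Proposition}\label{prop:tiles}
We can choose $g$, the ball $B$, and a splitting, called \emph{coarse}, with the following property. For a sequence $R\to\infty$ there are numbers $\rho\geq R$ and finite sets $\cT\subset\cR$ of elements in general position such that, with $L=\log\rho$:
\begin{enumerate}
\item $\sum_{\cT}v\geq R^nL^{-3}$ and $0<v\leq CR^n\rho^{-1/2}w$ on $\cT$. In particular $w(\cT)\geq\rho^{1/3}$.
\item For either splitting, $\gamma\in\cT$ and $(u,l)$ small, the matrix $h=u\gamma l$ has $l(h)$, $u(h)$, $h_+^{-1}$, $z(h)^{\pm1}$, $h_-$ of norm at most $\rho^C$. The fine and coarse pivots agree up to a factor $\rho^C$.
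\item $\theta(\pi h)\leq C$ for the fine splitting, and $\theta(\pi h)\leq\rho^{-\omega_R}$ for the coarse one, where $\omega_R\to\infty$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The translates of $B$ cover $B_R$. Apply Lemmas \ref{lem:hyp}.(1), \ref{lem:type} and \ref{lem:general}, enlarging $B$ and multiplying $R$ by a constant. For one $g$ and a sequence of $R$, the elements of $\cR$ of type $g$ in general position satisfy $\sum v\geq cR^n$.

If $s_1\geq\dots\geq s_n$ are the singular values of the linear part of $\gamma$, then $v(\gamma)\leq CR^j/(s_1\cdots s_j)$ for each $j$. Put $\rho(\gamma)=w(\gamma)\mi{\gamma}$. When $v(\gamma)>0$, the minors of $\gamma$ are at most $CR$ times the largest minor of its linear part. Since $1/w(\gamma)$ is the absolute value of a fine pivot, we get
$$v(\gamma)\leq C\,w(\gamma)\min\big(R^{n-1},\,R^{n+1}/\rho(\gamma)\big).$$
Sort the elements by the dyadic size $\rho$ of $\max(R,\rho(\gamma))$. One class has $\sum v\geq R^nL^{-2}$, and on it $v\leq CR^n\rho^{-1/2}w$.

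Consider the distribution on this class, weighted by $v$, of the vector $(\chi(a(\gamma))/L)_\chi$ in a product of copies of $[-\infty,\infty]$, and take a weak limit in $R$. We find subsets $\cT$ of definite proportion on which each coordinate either stays bounded or tends uniformly to $+\infty$ or $-\infty$. The characters of the last two kinds define the coarse $V_+$ and $V_-$. This is a splitting because the elements have type $g$.

By general position the coarse pivots are within a factor $\rho^C$ of the fine ones, so all minors of $h$ are at most $\rho^C$ times any pivot. This gives (2). Finally $\pi(\gamma)$ has singular values $e^{\chi(a(\gamma))}$. Expressing entries as quotients of minors gives $\|(\pi h)_+^{-1}\|\leq C\max_{V_+}e^{-\chi(a(\gamma))}$ and $\|(\pi h)_-\|\leq C\max_{V_-}e^{\chi(a(\gamma))}$. As $z(\pi h)\in K$ for the fine splitting, (3) follows.
\end{proof}

We call the elements of $\cT$ \emph{tiles}. From now on $R$ is large in this sequence. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on every choice except $R$. The constants $C$ do not depend on the parameters introduced in Sections \ref{sec:markers} and~\ref{sec:proof}.

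By (2) there is $C_1$ with the following property, for either splitting. If $x,x'$ are tight with $\theta\leq\rho^{-C_1}$, if $\gamma\in\cT$ and $h=u(x)\gamma l(x')$, then
\begin{equation}\label{eq:buffer}
d(x\gamma x')=d(x)d(h)d(x'),
\end{equation}
$\theta(x\gamma x')=o(1)$, and the outer factors of $x\gamma x'$ are within $o(1)$ of $l(x)$ and $u(x')$.

\subsection{The volume covered by a tile}

Let $z^{\rm lin}$ denote the linear part of $z$.

\begin{Lemma}\label{lem:volume}
For $\gamma\in\cT$, small $(u,l)$ and $z=z(u\gamma l)$,
$$v(\gamma)\leq\frac{C\,R^{n-1}\,w(\gamma)}{\max\big(|\phi(z)|,\ (1+|y(z)|)\,\mi{z^{\rm lin}}\big)}.$$
\end{Lemma}

\begin{proof}
Write $x=u\gamma l\cdot p$ and use $(x_+,p_0,p_-)$ as coordinates. Then $\mathrm dx\asymp w(\gamma)\,\mathrm dx_+\mathrm dp_0\,\mathrm dp_-$, and $x_0$ is the sum of $z(p_0)$ and a linear function of $(x_+,p_-)$. The coordinates range over a box $B_{CR}\times B_C\times B_C$. Let $Q\subset V_0$ be the sum of $B_R$ and the image of this box under the linear part of $x_0$. The proportion of the box where $|x_0|\leq CR$ is at most $CR^{\dim V_0}/\vol Q$. Since $V_-\neq0$, we get $v\leq CR^{n-1}w/\vol Q$.

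Up to a bounded dilation, $Q$ contains the unit ball, the columns of $z^{\rm lin}$, and also $z(0)$ because $v>0$. Hence $\vol Q\geq c\mi{z}\geq c|\phi(z)|$. Next, the projection of $Q$ to $P$ has volume at least $c(1+|y(z)|)$. The $P$-components of the columns of $z^{\rm lin}$ are bounded, so their other components lie in a bounded dilate of the section of $Q$ by the kernel of this projection. That section has volume at least $c\mi{z^{\rm lin}}$, which gives the second bound.
\end{proof}

Let $Y(\gamma)$ be the supremum of $1+|y(u\gamma l)|$ over small $(u,l)$, and $\osc(\gamma)$ the oscillation of $\phi(u\gamma l)$ over the same set.

\begin{Lemma}\label{lem:osc}
For $\gamma\in\cT$ and small $(u,l)$,
$$|\phi(u\gamma l)|\leq R^C\Big(\osc(\gamma)+\frac{w(\gamma)}{v(\gamma)Y(\gamma)}\Big).$$
\end{Lemma}

\begin{proof}
Let $\Pi(u,l)$ be the first pivot of $u\gamma l$ divided by that of $\gamma$, so that $|\Pi|\asymp1$ on small pairs. After multiplication by a power of $\Pi$, the functions $y$, the minors of $z^{\rm lin}$, and $\phi$ minus any constant become polynomials of bounded degree on $\mathfrak U\times\mathfrak L$. Small pairs are Zariski dense in this irreducible set, so a product of suprema over them is comparable to the supremum of the product. Lemma~\ref{lem:volume} thus gives $\sup\mi{z^{\rm lin}}\leq R^Cw/(vY)$.

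Choose $p\in B$ with $\gamma p\in B_R$. Decompose $U$ into its subgroups of positive, zero and negative characters. Since the orbit map $U\to V$ has a polynomial section, there are factors $u^*,l^*$ of elements of $U$, of norm at most $R^C$, with $u^*\gamma p\in V_0\oplus V_-$ and $l^{*-1}p\in V_+\oplus V_0$. Then $\Pi(u^*,l^*)=1$, and $z^*=z(u^*\gamma l^*)$ sends some point of $B_{R^C}$ into $B_{R^C}$. Hence $|\phi(z^*)|\leq C\mi{z^*}\leq R^C\mi{z^{*\rm lin}}$. By polynomial growth, $\mi{z^{*\rm lin}}\leq R^C\sup\mi{z^{\rm lin}}$ and $|\phi(z^*)-\phi(u\gamma l)|\leq R^C\osc(\gamma)$.
\end{proof}

\section{Strong contraction of the tiles}\label{sec:markers}

Let $\cG$ be the semigroup generated by the elements which are $1$-tight for both the fine and the coarse splitting. A product of sets always means a set of distinct group elements. By Lemma~\ref{lem:hyp}.(2), a first or last reduced factor of length $O(L)$ can be recovered from a product up to $O(L)$ choices. We use this without further comment.

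\subsection{Contracting words of large weight}

For a finite set $\cA\subset\cG$ put
$$\iota(\cA)=C_0\log\big(2\max_\cA\zeta\big),\qquad\cost(\cA)=\iota(\cA)-\log w(\cA),$$
with $C_0$ a large constant. Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:powers}
\cost(\cA)\geq0,\qquad w(\cA^j)\geq\big(e^{-\iota(\cA)/2}w(\cA)\big)^j.
\end{equation}
When a product of matrices preserving the filtration is expanded, at most $n$ factors in each term are off-diagonal. So for either splitting, and for $j$ large in terms of $\cA$,
\begin{equation}\label{eq:depth}
\theta\leq\big(C\max_\cA\,\theta\circ\pi\big)^j\quad\text{on }\cA^j.
\end{equation}

\begin{Lemma}\label{lem:coarse}
Let $M,\eps>0$. There is a finite $\cA\subset\cG$ such that, for large $R$, some power $\cK=\cA^{O(L)}$ has $w(\cK)\geq\rho^{-\eps}$ and satisfies $\theta\leq\rho^{-M}$ and $\zeta\leq\rho$ for the coarse splitting.
\end{Lemma}

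\begin{proof}
Take the tiles $\cT_0$ at a fixed radius $R_0$, with parameter $L_0$, and let $\cA=g^s\cT_0g^s$ with $s\asymp L_0$ large enough for \eqref{eq:buffer}. The cost of $\cA$ and the coarse $\log\zeta$ are at most $CL_0$. The coarse $\log\theta\circ\pi$ is at most $-\omega_{R_0}L_0$. Choose $R_0$ large and apply \eqref{eq:powers} and \eqref{eq:depth}.
\end{proof}

\subsection{An extremal argument}

\begin{Proposition}\label{prop:equal}
The coarse and fine splittings coincide.
\end{Proposition}

The idea is that a tile adds weight to a word, provided that it can be recovered from the word. If the splittings differ, this can be ensured by surrounding the tile with auxiliary words. The result is itself an auxiliary word, and a cheaper one.

\begin{proof}
Suppose they differ. The properties of $\cT$ used below are symmetric under inversion, so we may assume that a negative character occurs in the coarse $V_0$.

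For finite $\cA\subset\cG$, let $q(\cA)$ be the largest proportion, by weight, of elements $\gamma\in\cA$ whose sets $\gamma\cO$ meet one hyperplane of $\mathbb P$. Put
$$h(\cA)=-\iota(\cA)-\log q(\cA),\qquad r(\cA)=-\iota(\cA)-\log\max_\cA\theta\circ\pi.$$
By \eqref{eq:powers} we have:
\begin{itemize}
\item[$(*)$] If each letter $\gamma$ of a word of $\cA^j$ must have $\gamma\cO$ meeting a hyperplane determined by the previous letters, then the allowed words form a proportion at most $e^{-jh(\cA)}$ of $\cA^j$.
\end{itemize}

There is a set $\cB$ with $h(\cB),r(\cB)>0$. Indeed, take many $\tau\in\cG$ with the points $\tau v_0$ in general position in $\mathbb P$. Multiply them on the right by high powers of $g$, chosen to make their weights comparable. The resulting sets $\gamma\cO$ are disjoint and a hyperplane meets boundedly many of them. A high power of this set works, since $\iota$ grows logarithmically.

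Fix a constant $J\geq40(C_1+1)\cost(\cB)/h(\cB)+1$, and put
$$t(\cA)=\min\big(r(\cA),Jh(\cA)\big),\qquad\kappa=\inf_{t(\cA)>0}\frac{\cost(\cA)}{t(\cA)}\geq0.$$
Choose $M_1$ large in terms of $J$. Next choose $\cA$ with $t=t(\cA)>0$ and $\cost(\cA)/t\leq\kappa+\frac1{10}(3M_1+C_1+1)^{-1}$, and a large integer $k$. Finally take $\cK$ from Lemma~\ref{lem:coarse}, with $\eps=\frac1{100}$ and $M$ large in terms of all these choices. Set
$$i=\Big\lceil\frac{C_1L}{t}\Big\rceil,\qquad j=\Big\lceil\frac{M_1L}{t}\Big\rceil,\qquad j'=\Big\lceil\frac{(C_1+1)L}{Jh(\cB)}\Big\rceil,\qquad\cX=\cK\cT\cK\cK,$$
and $\cW=\cA^i\cX\cA^{3j}\cB^{j'}$. By \eqref{eq:buffer}, the elements of $\cX$ are coarsely tight and those of $\cW$ are tight for both splittings. Moreover $w(\cX)\geq\rho^{1/4}$.

\begin{Claim}\label{claim}
We have $w(\cW^k)\geq\rho^{-o(1)}\big(w(\cA^i)\,w(\cX)\,w(\cA^{3j})\,w(\cB^{j'})\big)^k$.
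\end{Claim}

Assume the claim, and let $\cA'=g^s\cW^kg^s\subset\cG$ with $s$ a large constant. Then $\iota(\cA')\leq CL$. Put $T=(i+3j)t$. The choice of $J$ gives $j'\cost(\cB)\leq L/20$, so
$$\cost(\cA')\leq k\big(\kappa T-L/10+o(L)\big)+CL.$$
By Proposition~\ref{prop:tiles}.(3), $r(\cA')\geq k(T-o(L))-CL$. Suppose that $\gamma\cO$ meets a given hyperplane, where $\gamma\in\cA'$. The suffix following any letter of a factor $\cA^{3j}$ or $\cB^{j'}$ maps $\cO$ into $\cO$, so these letters are constrained as in $(*)$. By the claim,
$$Jh(\cA')\geq kJ\big(3jh(\cA)+j'h(\cB)-o(L)\big)-CJL\geq k(T-o(L))-CJL.$$
For large $k$ we get $t(\cA')>0$ and $\cost(\cA')<\kappa\,t(\cA')$, a contradiction.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim}]
We add the factors from right to left. Only $\cX$ needs an argument. Consider triples $(x,\nu,W)\in\cX\times\cA^{3j}\times\cB^{j'}\cW^{k'}$, where $k'<k$, with the product weight. By induction their total weight is at least $\rho^{-C'}$, where $C'$ denotes constants independent of $M$ and $R$. We must show that the set of products $x\nu W$ keeps a proportion $\rho^{-o(1)}$ of this weight.

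Fix $\nu_*\in\cA^i$. The ratio of the coarse and fine second pivots of $\nu_*x\nu$ is a nonempty minor of $(\nu_*x\nu)_-$. By \eqref{eq:buffer} and Proposition~\ref{prop:tiles}.(2) it is at least $e^{-O(L)}$. So $\|(\nu_*x\nu)_-\|$ lies in one of $O(L)$ dyadic intervals, and we keep the triples of the heaviest one. Call such a triple \emph{late} if $x\nu W=\tilde x\tilde\nu\tilde W$ for another such triple with $|\tilde x|\leq|x|-L^2$. By Lemma~\ref{lem:hyp}.(2), each product comes from $O(L^3)$ triples which are not late. It suffices to show that late triples form a proportion $O(\rho^{-1})$ of all triples.

Apply Proposition~\ref{prop:nested} to the coarse splitting with $r=\rho^{C'}$, the gates being the last factors in $\cK$ of $\tilde x$ and $x$. The fine weight of $x\nu W$ is at most $\rho^{C'}$ times its coarse weight. Using Lemma~\ref{lem:count}.(1), the triples with bad product have weight at most $\rho^{C'-M/2}$, which is negligible. For the other late triples $\tilde x^{-1}x$ is coarsely tight. So, given $x$, there are at most $\rho^C$ possibilities for $\tilde x$ by Lemma~\ref{lem:count}.(1), and then $O(L)$ for $\tilde\nu$ by Lemma~\ref{lem:hyp}.(2). We fix them and bound the proportion of possible $\nu$.

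Put $\tilde\alpha=\nu_*\tilde x\tilde\nu$. Let $\alpha$ be $\nu_*x$ followed by the first $m$ letters of $\nu$, where $j\leq m<2j$. Both are tight left factors of $\nu_*x\nu W$. The dyadic condition gives $\|\tilde\alpha_-^{-1}(\nu_*x\nu)_-\|\geq\frac12$. The last $j$ letters of $\nu$ contract $V_-$ by $\rho^{-M_1}$, so $\Delta=\tilde\alpha_-^{-1}\alpha_-$ has norm at least $c\rho^{M_1}$.

Write $\nu_*x\nu W=\alpha\beta$, and let $l''$ be the lower factor of $u(\alpha)l(\beta)$. Formula \eqref{eq:prod} expresses $l(\alpha\beta)$ in terms of $\alpha$ and in terms of $\tilde\alpha$. Comparing the blocks from $\hat V_0$ to $V_-$ gives
$$\big\|\Delta\,l''_{-0}-\tilde\alpha_-^{-1}\big(l(\tilde\alpha)-l(\alpha)\big)_{-0}\,z(\alpha)\big\|\leq\rho^C.$$
So the point $l''(0)$ lies within $\rho^{C-M_1}$ of an affine hyperplane of $V_-$ determined by $\alpha$ and $\tilde\alpha$. This point is the intersection of $V_-$ with $u(\alpha)\beta(V_+\oplus V_0)$. To lie on the hyperplane is a linear condition on the Pl\"ucker point $\beta v_0$. The condition is nontrivial on $\mathbb P$, because $U$ is transitive on $V$, and it varies in a compact family.

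Now $\beta v_0\in\gamma\cO$, where $\gamma$ is the next letter of $\nu$. As $\cA$ is finite, for large $R$ the sets $\gamma\cO$ of all possible next letters meet a common hyperplane. By $(*)$, the possible $\nu$ form a proportion $O(L^2)e^{-jh(\cA)}$. Altogether the proportion is at most $\rho^{C-M_1/J}\leq\rho^{-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $\eps$ small and $M$ large. Take $\cK$ from Lemma~\ref{lem:coarse} and put $\cM=\cS\cK\cS$. We call its elements \emph{markers}. By Proposition~\ref{prop:equal} they satisfy $\theta\leq\rho^{-M}$ for the fine splitting, and $w(\cM)\geq\rho^{-\eps-o(1)}$. On markers, $|\cdot|$, $\phi$ and $y$ are $O(L)$.

\subsection{Blocks and chains}

A \emph{block} is an element $\mu x\mu'$, where $\mu,\mu'\in\cM$ and $x$ is $3$-tight with $\zeta(x)\leq\rho^{C_2}$. Here $C_2$ is a constant large enough for the blocks constructed below. All words in this section are products of at most $\rho^C$ factors with $\zeta\leq\rho^C$, so they have $\zeta\leq\rho^C$. We use Proposition~\ref{prop:nested} with $r=\rho^C$ and $\lambda=\rho^{-M}$, and put $\tau=\rho^{-M/4}$.

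For blocks $\alpha,\alpha'$ and $5\leq t\leq7$, write $\alpha\prec_t\alpha'$ if $\alpha'=\alpha\mu\delta$, where $\mu\in\cM$ and $\delta$ is $t$-tight with $\theta(\delta)\leq\rho^{-M/3}$ and $|\delta|\geq L^2/2$. By Proposition~\ref{prop:sign} and the choice of $\cS$,
\begin{equation}\label{eq:increase}
\alpha\prec_t\alpha'\ \Longrightarrow\ \phi(\alpha')\geq\phi(\alpha)+1.
\end{equation}

Call a set of blocks \emph{sparse} if the lengths of any two distinct aligned elements differ by at least $L^2$. Every finite set of blocks has a sparse subset of proportion $cL^{-2}$. Indeed, restrict the lengths to a unit interval modulo $L^2+1$. By Lemma~\ref{lem:hyp}.(2), the remaining conflicts form a graph of bounded chromatic number. Proposition~\ref{prop:nested} gives:

\begin{Observation}\label{obs:order}
Let $\alpha\neq\alpha'$ lie in a sparse set, with $|\alpha|\leq|\alpha'|$. Suppose that $\alpha\mu\beta=\alpha'\beta'$ is not bad, where $\mu\in\cM$ and $\beta,\beta'$ are tight, and that the left data of $\beta$ are within $t-\tau/2$ of $(1,f^+)$. Then $\alpha\prec_t\alpha'$.
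\end{Observation}

\begin{Lemma}\label{lem:kraft}
A set of blocks whose $\prec_5$-chains have at most $N$ elements has weight at most $CNL^2$. In particular, for $k\geq1$ the blocks with $\phi\leq k$ have weight at most $CkL^2$.
\end{Lemma}

\begin{proof}
The set is a union of $N$ sets with no related pair. So it suffices to bound by a constant the weight of a finite sparse set $\cA$ with no related pair. By Observation~\ref{obs:order}, the product map $\cA\times\cA^j\to\cA^{j+1}$ is injective over words which are not bad. By Lemma~\ref{lem:count}.(1), the pairs with bad product have weight at most $\rho^{C-M/2}\leq1$. Thus $w(\cA^{j+1})\geq c\,w(\cA)w(\cA^j)-1$ for $j\leq L^2$. If $w(\cA)$ were large, these weights would double at each step, contradicting Lemma~\ref{lem:count}.(2). The last statement follows from \eqref{eq:increase}.
\end{proof}

\subsection{Blocks made from tiles}

For $\gamma\in\cT$ and markers $\mu_1,\dots,\mu_4$, we form the \emph{tile block}
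$$\alpha=\mu_1\,(\mu_2\,\sigma\gamma\sigma'\mu_3)\,\mu_4,$$
with $\sigma,\sigma'$ in a finite set $\cS'\subset\cG$ described below. Put $u=u(\mu_1\mu_2\sigma)$ and $l=l(\sigma'\mu_3\mu_4)$. By \eqref{eq:buffer},
\begin{equation}\label{eq:phiblock}
\phi(\alpha)=\phi(\mu_1\mu_2\sigma)+\phi(u\gamma l)+\phi(\sigma'\mu_3\mu_4),\qquad|y(\alpha)|\leq Y(\gamma)+O(L).
\end{equation}

We take $\cS'$ to consist of elements $xg^sx$, with $s$ large and $x$ in a large finite subset of $\cG$. The pairs $(u,l)$ are then close to the pairs $(u(x),l(x'))$. By Zariski density, we can arrange that the values at these pairs control the norm of any polynomial of the degree occurring in Lemma~\ref{lem:osc}. As $(\sigma,\sigma')$ varies, $\phi(u\gamma l)$ therefore oscillates by at least $c\osc(\gamma)$. Given $\gamma$ and the markers, we choose $(\sigma,\sigma')$ so that changing one of these two letters lowers $\phi(\alpha)$ by at least $c\osc(\gamma)-C$.

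\begin{Lemma}\label{lem:largeosc}
Let $L\leq s\leq k$. The tile blocks with $\phi\leq k$ and $\osc(\gamma)\geq s$ have weight at most $CL^3k/s$.
\end{Lemma}

\begin{proof}
By the symmetry under inversion, it suffices to treat those for which the letter to be changed is $\sigma'$. Let $\alpha_0\prec_5\dots\prec_5\alpha$ be a chain of them with $\lceil L\rceil$ steps. Then $\delta=\alpha_0^{-1}\alpha$ has $\theta(\delta)\leq e^{-L^2}$ and $|\delta|\geq L^2$. Changing $\sigma'$ in $\alpha$ gives a block $\alpha x$, where $\|x^{\pm1}\|\leq e^{O(L)}$ and $|x|=O(L)$.

The pivots of $u(\alpha)x$ are comparable to $1$, and $u(\delta)$ is within $Ce^{-L^2}$ of $u(\alpha)$. So the block factors of $u(\delta)x$ are of size $e^{O(L)}$ and close to those of $u(\alpha)x$. It follows that $\delta x$ is tight, with left data close to those of $\delta$ and right data close to those of $\alpha x$. Proposition~\ref{prop:sign} gives $\phi(\alpha x)\geq\phi(\alpha_0)-C$, hence $\phi(\alpha)\geq\phi(\alpha_0)+cs$. Chains thus have at most $CLk/s$ elements, and Lemma~\ref{lem:kraft} applies.
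\end{proof}

\subsection{Blocks with small displacement}

We now improve Lemma~\ref{lem:kraft} by a power of $k$ when $y$ is small. We need the following estimate for random isometries of $P$.

\begin{Lemma}\label{lem:nash}
Let $x_{i}=h_ix_{i-1}$, where $x_0\in P$ and the $h_i$ are independent random isometries taking each of their values with probability at least $c$. Let $T_i$ be the set of quotients $hh'^{-1}$ of values of $h_i$. Suppose that every element of $T_i$ moves $0$ by at most $1/c$, and that each point is moved by at least $c$ by some element of $T_i$. Then for $\Lambda\geq2$,
$$\sum_{i=1}^N\Pr(|x_i|\leq\Lambda)\leq\Lambda^CN^{5/6}.$$
\end{Lemma}

\begin{proof}
Let $F_i(x)=\Pr(|x_i-x|\leq2\Lambda)$. This is an average of isometric images of $F_{i-1}$, with variance $e_i=\|F_{i-1}\|_2^2-\|F_i\|_2^2$. Hence $\sum e_i\leq\Lambda^C$, and each element of $T_i$ moves $F_i$ by at most $C\sqrt{e_i}$ in $L^2$.

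Consider the images of $0$ under words of length at most $\ell$ in $T_i$. Their circumcenter is moved by at least $c$, so their squared circumradius grows by $c^2/4$ when $\ell$ increases by one. For any $J\geq1$ there are therefore $J$ words of length at most $C(J\Lambda)^2$ sending $B_\Lambda$ to disjoint balls. Put $p_i=\Pr(|x_i|\leq\Lambda)$. Since $F_i\geq p_i$ on $B_\Lambda$, its average on each of these balls is at least $p_i-C(J\Lambda)^2\sqrt{e_i}$. As $\int F_i=\vol B_{2\Lambda}$, we get $p_i\leq C/J+C(J\Lambda)^2\sqrt{e_i}$. Sum over $i$ with $J=\lceil N^{1/6}\rceil$.
\end{proof}

\begin{Proposition}\label{prop:smally}
Let $L^2\leq k\leq\rho^C$ and $\Lambda\geq2$. The tile blocks with $\phi\leq k$ and $|y|\leq\Lambda$ have weight at most $\rho^{2\eps}\Lambda^Ck^{11/12}$.
\end{Proposition}

\begin{proof}
Let $\cA$ be a sparse set of such blocks and $N=\lceil\sqrt k\rceil$. By changing letters along chains, we shall produce many nearly disjoint copies of $\cA$.

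\emph{Chains.} The \emph{depth} of $\alpha$ is the largest number of steps of a $\prec_t$-chain in $\cA$ ending at $\alpha$. It is at most $Ck$ and nondecreasing in $t$. We can therefore fix $t\in[5,6]$ such that the elements whose depth changes between $t$ and $t+\tau$ have weight at most $\rho^C\tau$. Call them \emph{exceptional}, and let $\cA_i$ be the set of other elements of depth $i$. No two elements of $\cA_i$ are related by $\prec_{t+\tau}$.

For each $\alpha$ of positive depth, choose a \emph{parent} $\alpha_0$ of depth one less and a factorization $\alpha=\alpha_0\mu\delta$. By Lemma~\ref{lem:count}.(2), the exceptional elements and their descendants have weight at most $\rho^C\tau$. By Lemma~\ref{lem:kraft}, the elements of depth at most $N$ have weight at most $CNL^2$. It remains to bound the weight $m$ of the set $\cA^*$ of all other elements, and we may assume $m\geq1$.

\emph{Changing letters.} A \emph{state} of level $i$ is a triple $(\alpha,\beta,\xi)$. Here $\alpha\in\cA_i$; the element $\beta$ is a nonempty product of at most $Ck$ factors $\mu\delta$, with $\mu\in\cM$ and $\delta$ among the pieces just chosen; and $0\leq\xi<w(\alpha\beta)$. Its \emph{word} is $\alpha\beta$. Give the set $X_i$ of these states the Lebesgue measure in $\xi$. We discard the states with a bad word, which have measure at most $\rho^{C-M/2}$. By Observation~\ref{obs:order}, a remaining state of $X_i$ is determined by its word and by $\xi$.

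Given $s_i\in[0,1)$, we define a partial map $S_i:X_{i+1}\to X_i$. For a state $(\alpha,\beta,\xi)$, write $\alpha\beta=\alpha_0\sigma_0\beta'$, where $\alpha_0$ is the parent and $\sigma_0\in\cS$ is the first letter of the marker following it. Place the intervals $[0,w(\alpha_0\sigma\beta'))$, for $\sigma\in\cS$, end to end around a circle, and rotate by the fraction $s_i$ of a turn. If the point $\xi$ of the interval of $\sigma_0$ goes to the point $\xi'$ of the interval of $\sigma$, put $S_i(\alpha,\beta,\xi)=(\alpha_0,\sigma\beta',\xi')$. By Lemma~\ref{lem:letters}.(1), $\sigma\beta'$ determines $\sigma$. So $S_i$ is injective, and it preserves measure.

For $1\leq j\leq N$, let $X_j^*\subset X_j$ consist of the states $(\alpha_j,\alpha_j^{-1}\alpha,\xi)$, where $\alpha\in\cA^*$ and $\alpha_j$ is its ancestor of depth $j$. Its image $I_j\subset X_0$ under $S_0\cdots S_{j-1}$ has measure between $m/2$ and $m$. Followed by a marker, the word of a state of $I_j$ is a block with $\phi\leq Ck$. By Lemma~\ref{lem:kraft}, the union of the $I_j$ has measure at most $\rho^{\eps+o(1)}k$.

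\emph{Overlaps.} Choose the $s_i$ independently and uniformly. For $j<j'$, injectivity identifies $I_j\cap I_{j'}$ with a set of states of $X_{j'}^*$ which $S_j\cdots S_{j'-1}$ maps into $X_j^*$. The word obtained then has $|y|\leq\Lambda$.

Fix a state of $X_{j'}^*$, and let $(\alpha_j,\beta_j,\xi_j)$ be its successive images, ignoring the discarded set. Put $x_j=z(\alpha_j)^{-1}\cdot y(\alpha_j\beta_j)\in P$. The event above implies $|x_j|\leq2\Lambda$. At each step the new letter $\sigma$ has probability proportional to $w(\alpha_j\sigma\beta')$, and in the notation of Lemma~\ref{lem:letters}.(2),
$$x_j=k_\sigma k_{\sigma_0}^{-1}\,z(\alpha_j)^{-1}z(\alpha_{j+1})\,x_{j+1}.$$
These probabilities and isometries depend on the earlier choices only through $l(\beta')$. Since $\beta'$ begins with a fixed element of $\cK$, they vary by at most $\rho^{C-M}$. Outside an event of probability $\rho^{C-M}$, the process can thus be coupled to stay within distance $1$ of one satisfying the hypotheses of Lemma~\ref{lem:nash}.

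Therefore the expected value of $\sum_{j,j'}|I_j\cap I_{j'}|$ is at most $m\Lambda^CN^{11/6}$. By the Cauchy--Schwarz inequality, for some choice of the $s_i$ the union of the $I_j$ has measure at least $m\Lambda^{-C}N^{1/6}$. Hence $m\leq\rho^{\eps+o(1)}\Lambda^CkN^{-1/6}$, which proves the proposition.
\end{proof}

\subsection{End of the proof}

A tile block has weight comparable to $w(\gamma)\prod w(\mu_i)$, and it arises in $O(L^4)$ ways. Choose for each tile block $\alpha$ the way which maximizes $p(\alpha)=v(\gamma)/w(\gamma)$. Proposition~\ref{prop:tiles}.(1) gives $\sum p(\alpha)w(\alpha)\geq\rho^{-5\eps}R^n$. As $\phi\leq\rho^C$ on tile blocks, there is $k$ such that the set $\cA$ of tile blocks with $k/2<\max(\phi,L^2)\leq k$ satisfies
\begin{equation}\label{eq:final}
\sum_{\alpha\in\cA}p(\alpha)w(\alpha)\geq\rho^{-6\eps}R^n.
\end{equation}
By Lemma~\ref{lem:kraft}, $w(\cA)\leq CkL^2$. Since $p\leq CR^n\rho^{-1/2}$, we get $k\geq\rho^{1/3}$. By \eqref{eq:phiblock} we then have $\phi(u\gamma l)\geq k/3$ for every $\alpha\in\cA$, and Lemma~\ref{lem:volume} gives $p\leq CR^{n-1}/k$ on $\cA$. The sum in \eqref{eq:final} is thus at most $CL^2R^{n-1}$, so that
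$$R\leq\rho^{7\eps},\qquad p\leq\rho^{C\eps}/k\quad\text{on }\cA.$$

Put $\Lambda=\rho^{c_1}$, where $c_1>0$ is a small constant independent of $\eps$. By Lemma~\ref{lem:osc}, each $\alpha\in\cA$ falls into one of three classes.
\begin{itemize}
\item $\osc(\gamma)\geq k\rho^{-C\eps}$. By Lemma~\ref{lem:largeosc} this class has weight at most $\rho^{C\eps}$, so it contributes at most $\rho^{C\eps}/k$ to \eqref{eq:final}.
\item $Y(\gamma)\geq\Lambda$ and $p(\alpha)\leq\rho^{C\eps}/(k\Lambda)$. This class contributes at most $\rho^{C\eps}/\Lambda$.
\item $Y(\gamma)<\Lambda$. Then $|y(\alpha)|\leq2\Lambda$, and by Proposition~\ref{prop:smally} this class contributes at most $\rho^{C\eps}\Lambda^Ck^{-1/12}$.
\end{itemize}
For small $c_1$ the total is at most $\rho^{C\eps-c}$, where $C$ and $c$ do not depend on $\eps$. For small $\eps$ and large $R$ this contradicts \eqref{eq:final}, and Theorem~\ref{thm:main} is proved. \qed

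\end{document}
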